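\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ddiv}{div}
\newcommand{\hvol}{\widehat{\vol}}

\begin{document}

\title[Termination of flips and the tangent sheaf]{Termination of flips and\\ stability of the tangent sheaf}
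\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a projective $\Q$-factorial NQC klt generalised pair admits an infinite sequence of flips, then its tangent sheaf is semistable of slope zero with respect to a non-zero movable curve class. This gives the termination of all flips, in every dimension and with no inductive hypothesis, for several classes of uniruled varieties. They include all varieties birational to a conic bundle over a variety of general type, and all manifolds with big tangent bundle.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the conjecture that every sequence of flips is finite. For klt pairs it is known in dimension three \cite{Kaw92,Sho96} and, when the boundary is rational, in dimension four \cite{OAI26}. In arbitrary dimension, Hashizume \cite{Has26} recently proved it for klt pairs with big boundary, following work on programs of general type in \cite{HQZ25,HLZ25}. After a perturbation of the boundary, his theorem also covers the klt pairs $(X,B)$ for which $K_X+B$ or $-(K_X+B)$ is big.

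These results draw their positivity from the canonical class and the boundary. On a uniruled variety this is often too little. For instance, let $X$ be a blowup of $\PP^1\times S$, where $S$ is a positive-dimensional variety of general type. Then neither $K_X$ nor $-K_X$ is pseudoeffective, since the positive and the negative part of the tangent sheaf work against each other in its determinant. We show that both parts can be used separately.

We work with generalised pairs $(X,B+M)$, which are recalled in Section \ref{sec:prelim}; the reader may take $M=0$ throughout. A class $\gamma\in N_1(X)_\R$ on a $\Q$-factorial projective variety $X$ is \emph{movable} if $D\cdot\gamma\geq0$ for every effective divisor $D$ on $X$.

\begin{dfn}\label{dfn:CY}
A \emph{Calabi--Yau class} of a projective $\Q$-factorial generalised pair $(X,B+M)$ is a non-zero movable class $\gamma$ such that
\begin{enumerate}[\normalfont (a)]
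\item $K_X\cdot\gamma=(B+M)\cdot\gamma=0$, and
\item the tangent sheaf $T_X$ is $\gamma$-semistable, that is, $c_1(\cF)\cdot\gamma\leq0$ for every coherent subsheaf $\cF\subseteq T_X$.
\end{enumerate}
\end{dfn}

Our main result says that such classes are the only possible obstruction to termination.

\begin{thm}\label{thm:main}
Let $(X,B+M)$ be a projective $\Q$-factorial NQC klt generalised pair which has no Calabi--Yau class.

Then there exists an ample $\R$-divisor $A$ on $X$ such that every sequence of $(K_X+B+M)$-flips and divisorial contractions is also a sequence of $(K_X+B+M+A)$-flips and divisorial contractions. Moreover, there are only finitely many such sequences.

In particular, every $(K_X+B+M)$-MMP terminates.
\end{thm}

Without any assumption on the generalised pair, we obtain the following restriction on a counterexample to the conjecture. Here we identify the spaces of curve classes of $\Q$-factorial varieties which are isomorphic in codimension one.

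\begin{thm}\label{thm:infinite}
Let $X_0\dashrightarrow X_1\dashrightarrow\cdots$ be an infinite sequence of flips of a projective $\Q$-factorial NQC klt generalised pair $(X_0,B+M)$, and let $R_i$ be the extremal ray which is flipped on $X_i$. Then $(X_0,B+M)$ has a Calabi--Yau class which belongs, for every $k$, to the closed convex cone spanned by the rays $R_i$ with $i\geq k$.
\end{thm}

The hypothesis of Theorem \ref{thm:main} is easy to verify in a number of situations. The first one concerns fibrations over varieties of general type. We stress that the fibration is only a rational map, and that the MMP is not assumed to be relative over its base.

\begin{cor}\label{cor:fibration}
Let $(X,B+M)$ be a projective $\Q$-factorial NQC klt generalised pair. Let $p\colon W\to X$ be a resolution, and let $f\colon W\to S$ be a surjective morphism to a smooth projective variety of general type. Assume that $p^*\big(aK_X+b(B+M)\big)$ is big over $S$ for some $a,b\in\R$. Then the conclusions of Theorem \ref{thm:main} hold.
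\end{cor}

This applies, for example, to every projective manifold whose maximal rationally connected (MRC) fibration has a base of general type and general fibres with big anticanonical class. When the fibres are curves, the remaining hypothesis depends only on the birational class of $X$.

\begin{cor}\label{cor:conic}
Let $(X,B+M)$ be a projective $\Q$-factorial NQC klt generalised pair of dimension $n$. Assume that $X$ is uniruled and admits a dominant rational map to a variety of general type of dimension $n-1$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{cor}

The second situation is that of positive tensor fields.

\begin{cor}\label{cor:tensor}
Let $(X,B+M)$ be a projective $\Q$-factorial NQC klt generalised pair. Assume that there exist a big divisor $D$, integers $a,b\geq0$ and an inclusion
\[ \OO_X(D)\subseteq\big(T_X^{\otimes a}\otimes(\Omega^1_X)^{\otimes b}\big)^{**}. \]
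Then the conclusions of Theorem \ref{thm:main} hold. In particular, they hold if $X$ is smooth and $T_X$ is big.
\end{cor}

The closest earlier work on uniruled varieties is due to Tran \cite{Tra26}, who compares $K_X$ with the canonical class of the MRC foliation. He proves termination when the MRC quotient is a curve, assuming termination in lower dimensions. For quotients of higher dimension he needs, in addition, a special termination conjecture for foliations, and he obtains an unconditional result for fivefolds with rational coefficients. Corollaries \ref{cor:fibration} and \ref{cor:conic} place restrictions on the fibration, but they are unconditional in every dimension.

We do not prove the termination conjecture in full: our results leave it open for pairs which have a Calabi--Yau class. The finiteness assertion of Theorem \ref{thm:main} can fail for such pairs, as the blowup of $\PP^2$ at nine very general points shows. Note also that if $X$ is smooth and not uniruled, then condition (b) of Definition \ref{dfn:CY} follows from condition (a) by \cite{CP19}, so in this case we gain nothing over \cite{Has26}.

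\medskip

We close this introduction with a sketch of the proof. Call a divisor on $X$ \emph{tame} if its order of vanishing on the models $Y$ of the MMP is bounded by a fixed multiple of the log discrepancy function of $Y$. The new ingredient is Proposition \ref{prop:forms}: it implies that the divisor of \emph{every} rational differential form on $X$, of any degree, is tame, although its intersection numbers with the flipping curves may have either sign. If no big divisor is tame, then a hyperplane which separates the tame divisors from the big ones is given by a Calabi--Yau class. If an ample divisor is tame, then we follow the method of Han, Qi and Zhuang \cite{HQZ25} to bound the local volumes of all the models from below, and with them the Cartier indices and the minimal log discrepancies from above. This allows us to add a fixed ample divisor to the boundary without losing any step of the MMP, and we conclude by \cite{Has26}.

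\section{Preliminaries}\label{sec:prelim}

All varieties are normal and defined over $\C$. A birational map is a \emph{birational contraction} if it extracts no divisors. The Negativity lemma is \cite[Lemma 3.39]{KM98}.

By a \emph{valuation} we mean a valuation $v=\ord_E$, where $E$ is a prime divisor on a smooth birational model. If $D$ is an $\R$-Cartier $\R$-divisor on a projective model $Y$, then $v(D)$ is the coefficient of $E$ in the pullback of $D$. Canonical divisors on birational varieties are always defined by one and the same rational form of top degree.

Let $\varphi\colon X\dashrightarrow Y$ be a birational contraction between $\Q$-factorial projective varieties. For an $\R$-divisor $D$ on $X$ we write $D_Y:=\varphi_*D$, and we set
\[ e_Y(D,v):=v(D_Y)-v(D). \]
This number is linear in $D$ and depends only on the numerical class of $D$. Indeed, let $(p,q)\colon W\to X\times Y$ resolve $\varphi$. If $D\equiv0$, then $p^*D-q^*D_Y$ is $q$-exceptional and numerically trivial over $Y$, hence zero by the Negativity lemma. In particular, $\varphi_*\colon N^1(X)_\R\to N^1(Y)_\R$ is well defined. We denote its dual by $\varphi^*\colon N_1(Y)_\R\to N_1(X)_\R$.

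\subsection{Generalised pairs}

Generalised pairs were introduced in \cite{BZ16}. A \emph{projective $\Q$-factorial NQC generalised pair}, or \emph{g-pair} for short, consists of a $\Q$-factorial projective variety $X$, an effective $\R$-divisor $B$ on $X$, a projective birational morphism $X'\to X$, and an $\R$-divisor $M'=\sum\mu_lM'_l$ on $X'$, where $\mu_l>0$ and the $M_l'$ are nef Cartier divisors. We denote by $M$ and $M_l$ the pushforwards of $M'$ and $M_l'$ to $X$, and we write the g-pair as $(X,B+M)$. The model $X'$ may be replaced by any higher one.

Let $v=\ord_E$, where $E$ is a divisor on $f\colon X'\to X$, and let $A_X(v)$ be its log discrepancy with respect to $X$. The numbers
\[ m_{l,X}(v):=\mult_E(f^*M_l-M'_l) \]
are non-negative by the Negativity lemma. The \emph{log discrepancy} of $v$ with respect to the g-pair is
\begin{equation}\label{eq:logdisc}
A_{X,B+M}(v):=A_X(v)-v(B)-\sum\mu_l\,m_{l,X}(v)\leq A_X(v).
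\end{equation}
The g-pair is \emph{klt} if $A_{X,B+M}(v)>0$ for all $v$. In this case $X$ is klt as well.

A birational contraction $X\dashrightarrow Y$ as above induces a g-pair $(Y,B_Y+M_Y)$ with the same nef divisor $M'$. We abbreviate its log discrepancies by $A_{Y,B+M}(v)$. By the definitions,
\begin{equation}\label{eq:excess}
\begin{split}
e_Y(K_X,v)&=A_X(v)-A_Y(v),\\
e_Y(K_X+B+M,v)&=A_{X,B+M}(v)-A_{Y,B+M}(v).
\end{split}
\end{equation}

\begin{lem}\label{lem:fixed}
Let $(X,B+M)$ be a klt g-pair, let $D$ be an $\R$-divisor on $X$, and let $H$ be an ample Cartier divisor on $X$. Then there exists $c>0$ such that for every valuation $v$:
\begin{enumerate}[\normalfont (a)]
\item $A_X(v)\leq c\,A_{X,B+M}(v)$,
\item $|v(D)|\leq c\,A_X(v)$,
\item $v(G)\leq c\,m\,A_X(v)$ for all $m\geq1$ and all $G\in|mH|$.
\end{enumerate}
\end{lem}

\begin{proof}
The klt condition can be tested on a single log resolution. Hence $\big(X,(1+\eta)B+(1+\eta)M\big)$ is klt for some $\eta>0$, which gives $A_{X,B+M}\geq\frac{\eta}{1+\eta}A_X$. For (b) we may assume that $D\geq0$, and then $(X,\eta D)$ is klt for some $\eta>0$. Part (c) is the positivity of the $\alpha$-invariant of an ample divisor on a klt variety, see \cite[Theorem A]{BJ20}.
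\end{proof}

\subsection{Steps of the MMP}

A \emph{birational step} of the MMP of a klt g-pair $(Y,B+M)$ is the flip or the divisorial contraction $\psi\colon Y\dashrightarrow Y^+$ of a $(K_Y+B+M)$-negative extremal ray. The variety $Y^+$ is again projective and $\Q$-factorial. We need the following standard lemma.

\begin{lem}\label{lem:step}
Let $\psi\colon Y\dashrightarrow Y^+$ be a birational step of the MMP of a klt g-pair $(Y,B+M)$. Let $\theta\colon Y\to Z$ be the corresponding extremal contraction, and let $C$ be a curve contracted by $\theta$. Set
\[ L:=K_Y+B+M\quad\text{and}\quad g(v):=A_{Y^+,B+M}(v)-A_{Y,B+M}(v). \]
\begin{enumerate}[\normalfont (a)]
\item We have $g(v)\geq0$ for every valuation $v$, and $g(v)>0$ if the centre of $v$ on $Z$ is contained in $\theta(\Exc\theta)$.
\item For every $\R$-divisor $D$ on $Y$ and every valuation $v$ we have
\[ v(\psi_*D)-v(D)=\frac{D\cdot C}{-L\cdot C}\,g(v). \]
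\end{enumerate}
\end{lem}

\begin{proof}
Let $v=\ord_E$, and let $(p,q)\colon W\to Y\times Y^+$ be a resolution of $\psi$ on which $E$ is a divisor. Set $G:=p^*L-q^*\psi_*L$, so that $\mult_EG=g(v)$ by \eqref{eq:excess}. The divisor $G$ is exceptional over $Z$, and $-G$ is nef over $Z$. By the Negativity lemma, $G$ is effective, and every fibre of $W\to Z$ is either contained in $\Supp G$ or disjoint from it. The fibre over a point of $\theta(\Exc\theta)$ contains a curve which is not contracted by $p$, and $G$ is negative on this curve. Thus the whole fibre lies in $\Supp G$, and (a) follows.

For (b), set $\lambda:=(D\cdot C)/(L\cdot C)$ and $D':=D-\lambda L$. Then $D'$ is numerically trivial over $Z$. Therefore the $q$-exceptional divisor $p^*D'-q^*\psi_*D'$ is numerically trivial over $Y^+$, hence zero. This yields $v(\psi_*D)-v(D)=-\lambda g(v)$.
\end{proof}

\subsection{Local volumes}

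Let $y$ be a closed point of a klt variety $Y$ of dimension $n$. For a valuation $v$ with centre $y$, set
\[ \mathfrak a_k(v):=\{h\in\OO_{Y,y}\mid v(h)\geq k\},\qquad \vol(v):=\limsup_{k\to\infty}\frac{\dim_\C\OO_{Y,y}/\mathfrak a_k(v)}{k^n/n!}. \]
The \emph{local volume} of $Y$ at $y$ is
\[ \hvol(y,Y):=\inf_v A_Y(v)^n\vol(v), \]
where $v$ runs through the valuations with centre $y$. The original definition in \cite{Li18} allows all real valuations, but the infimum is the same by \cite{LX20}. We use two theorems of Xu and Zhuang.

\begin{thm}\label{thm:XZ}
For every positive integer $n$ and every $\nu>0$ there exist positive integers $N$ and $a$ with the following property. If $y$ is a closed point of an $n$-dimensional klt variety $Y$ with $\hvol(y,Y)\geq\nu$, then:
\begin{enumerate}[\normalfont (a)]
\item $ND$ is Cartier at $y$ for every $\Q$-Cartier integral divisor $D$ on $Y$,
\item there exists a valuation $v$ with centre $y$ such that $A_Y(v)\leq a$.
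\end{enumerate}
\end{thm}

Part (a) is \cite[Corollary 1.4]{XZ21}. Part (b) follows from \cite[Theorem 1.3]{XZ24}, or alternatively from the boundedness of minimal log discrepancies proved in \cite{Lan26}.

\subsection{Pairs with big boundary}

The following is Hashizume's theorem \cite{Has26}.

\begin{thm}\label{thm:Has}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair such that $\Delta$ is big. Then every $(K_X+\Delta)$-MMP terminates.
\end{thm}

We apply it in the following form.

\begin{cor}\label{cor:Has}
Let $(X,B+M)$ be a klt g-pair and let $A$ be an ample $\R$-divisor on $X$. Then there are only finitely many sequences of $(K_X+B+M+A)$-flips and divisorial contractions starting from $X$, and each of them is finite.
\end{cor}

\begin{proof}
Take $f\colon X'\to X$ to be a log resolution, and write $K_{X'}+B'+M'=f^*(K_X+B+M)$. Since $M'+f^*A$ is nef and big, there exists $0\leq G'\sim_\R M'+f^*A$ such that $(X',B'+G')$ is sub-klt. Set $\Delta:=f_*(B'+G')$. Then $(X,\Delta)$ is klt and $\Delta\sim_\R B+M+A$ is big.

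The finite sequences in question form a rooted tree, which has no infinite branch by Theorem \ref{thm:Has}. Let $Y$ be the last variety of such a sequence. Then $(Y,\Delta_Y)$ is klt and $\Delta_Y$ is big, so $\Delta_Y$ is $\R$-linearly equivalent to the sum of a klt boundary and an ample $\R$-divisor. By the Cone theorem, $Y$ has only finitely many $(K_Y+\Delta_Y)$-negative extremal rays. Hence the tree is finite by K\H{o}nig's lemma.
\end{proof}

\section{Divisors of differential forms}\label{sec:forms}

Let $\omega$ be a non-zero rational $q$-form on a variety $Y$. For a prime divisor $P$ on $Y$ with local equation $t$, let $\ord_P\omega$ be the largest integer $k$ such that $t^{-k}\omega$ is regular at the generic point of $P$. We set
\[ \ddiv_Y\omega:=\sum_P(\ord_P\omega)\,P. \]
The coefficient of $P$ depends only on the local ring of $P$. Consequently, if $\varphi\colon X\dashrightarrow Y$ is a birational contraction, then
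\begin{equation}\label{eq:push}
\varphi_*\ddiv_X\omega=\ddiv_Y\omega.
\end{equation}

These divisors are related to subsheaves of the tangent sheaf as follows. Let $\cF\subseteq T_X$ be a saturated subsheaf of corank $q\geq1$. Away from a subset of codimension two, $\det(T_X/\cF)^*$ is a line subbundle of $\Omega_X^q$. If $\omega$ is a non-zero rational section of this subbundle, then
\begin{equation}\label{eq:conormal}
\ddiv_X\omega\sim K_X+c_1(\cF).
\end{equation}

We also need logarithmic orders. Let $v=\ord_E$, and let $t$ be a local equation of $E$. We denote by $w_v(\omega)$ the largest integer $k$ such that $t^{-k}\omega$ is a section of $\Omega^q(\log E)$ at the generic point of $E$. Wedge products of logarithmic forms are logarithmic, hence
\begin{equation}\label{eq:wedge}
w_v(\omega)+w_v(\eta)\leq w_v(\omega\wedge\eta)\quad\text{if }\omega\wedge\eta\neq0.
\end{equation}
If $\vartheta$ is a form of top degree and $X$ is a $\Q$-factorial projective model, then
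\begin{equation}\label{eq:top}
w_v(\vartheta)=\ord_E\vartheta+1=v(\ddiv_X\vartheta)+A_X(v).
\end{equation}

The next lemma rests on the extension theorem of Greb, Kebekus, Kov\'acs and Peternell \cite[Theorem 1.4]{GKKP11}: a regular differential form on the smooth locus of a klt variety extends to a regular form on every log resolution. We combine it with a cyclic cover, as in their proof of the Bogomolov--Sommese vanishing theorem.

\begin{lem}\label{lem:extension}
Let $Y$ be a $\Q$-factorial projective klt variety, and let $\omega$ be a non-zero rational $q$-form on $Y$. Then $v(\ddiv_Y\omega)\leq w_v(\omega)$ for every valuation $v$.
\end{lem}

\begin{proof}
Set $D:=\ddiv_Y\omega$ and let $v=\ord_E$. Pick an affine open neighbourhood $U$ of the generic point of the centre of $v$, and a positive integer $r$, such that $rD|_U$ is the divisor of a rational function. Let $h$ be an $r$-th root of this function, and let $\pi\colon\widetilde U\to U$ be the normalisation of $U$ in the field $\C(U)(h)$. Then $\pi$ is finite and \'etale in codimension one. Hence $\widetilde U$ is klt by \cite[Proposition 5.20]{KM98}, and
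\[ \ddiv_{\widetilde U}\pi^*\omega=\pi^*D=\ddiv h. \]
Thus the form $h^{-1}\pi^*\omega$ is regular on the smooth locus of $\widetilde U$, and so it is regular on every log resolution of $\widetilde U$.

Let $\widetilde v=\ord_{\widetilde E}$ be a valuation of $\C(\widetilde U)$ which lies over $v$, with ramification index $e$. It has a centre on $\widetilde U$ because $\pi$ is finite. By the previous paragraph,
\[ w_{\widetilde v}(\pi^*\omega)\geq\widetilde v(h)=e\,v(D). \]
On the other hand, the pullback of $\Omega^q(\log E)$ is equal to $\Omega^q(\log\widetilde E)$ at the generic point of $\widetilde E$, since we are in characteristic zero. Therefore $w_{\widetilde v}(\pi^*\omega)=e\,w_v(\omega)$, and the lemma follows.
\end{proof}

We now apply the lemma on two different models, to two forms of complementary degrees. The point of the following estimate is that its right hand side does not depend on $Y$.

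\begin{prop}\label{prop:forms}
Let $X$ be a $\Q$-factorial projective klt variety, and let $\omega$ be a non-zero rational $q$-form on $X$. Then there exists $c>0$ such that
\[ e_Y(\ddiv_X\omega,v)\leq c\,A_X(v) \]
for every birational contraction $X\dashrightarrow Y$ to a $\Q$-factorial projective klt variety and for every valuation $v$.
\end{prop}

\begin{proof}
Fix a rational form $\eta$ of degree $\dim X-q$ such that $\omega\wedge\eta\neq0$, and set
\[ T:=\ddiv_X(\omega\wedge\eta)-\ddiv_X\omega-\ddiv_X\eta. \]
Apply Lemma \ref{lem:extension} to $\omega$ on $Y$ and to $\eta$ on $X$. Together with \eqref{eq:wedge} and \eqref{eq:top}, this gives
\begin{align*}
v(\ddiv_Y\omega)+v(\ddiv_X\eta)&\leq w_v(\omega)+w_v(\eta)\leq w_v(\omega\wedge\eta)\\
&=v\big(\ddiv_X(\omega\wedge\eta)\big)+A_X(v).
\end{align*}
By \eqref{eq:push} we obtain
\[ e_Y(\ddiv_X\omega,v)=v(\ddiv_Y\omega)-v(\ddiv_X\omega)\leq v(T)+A_X(v). \]
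We conclude by Lemma \ref{lem:fixed}(b).
\end{proof}

\section{Tame divisors}\label{sec:tame}

In order to treat Theorems \ref{thm:main} and \ref{thm:infinite} at the same time, we allow a restriction on the rays which the MMP may use.

\begin{notation}\label{notation}
Let $(X,B+M)$ be a klt g-pair of dimension $n$, set $L:=K_X+B+M$, and fix a closed convex cone $\cR\subseteq N_1(X)_\R$. Consider a finite sequence
\[ X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_k,\qquad k\geq0, \]
of birational steps of the $L$-MMP. Let $\varphi_i\colon X\dashrightarrow X_i$ be the induced maps, and let $R_i$ be the ray contracted on $X_i$. We call this an \emph{$\cR$-sequence} if $\varphi_i^*R_i\subseteq\cR$ for all $i<k$. In that case each $X_i$, together with the map $\varphi_i$, is called an \emph{$\cR$-model}.
\end{notation}

By Lemmas \ref{lem:fixed}(a) and \ref{lem:step}(a) and by \eqref{eq:logdisc}, there exists $c_0>0$ such that
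\begin{equation}\label{eq:compare}
A_X(v)\leq c_0A_{X,B+M}(v)\leq c_0A_{Y,B+M}(v)\leq c_0A_Y(v)
\end{equation}
for every $\cR$-model $Y$ and every valuation $v$. In particular, every $\cR$-model is klt.

\begin{dfn}
Assume Notation \ref{notation}. An $\R$-divisor $D$ on $X$ is \emph{tame} if there exists $c>0$ such that
\[ e_Y(D,v)\leq c\,A_Y(v) \]
for every $\cR$-model $Y$ and every valuation $v$.
\end{dfn}

Tameness depends only on the numerical class of $D$, and the tame classes form a convex cone in $N^1(X)_\R$.

\begin{lem}\label{lem:tame}
Assume Notation \ref{notation}. The following divisors are tame:
\begin{enumerate}[\normalfont (a)]
\item $\pm K_X$ and $\pm L$,
\item $-G$, for every effective $\R$-divisor $G$,
\item $\ddiv_X\omega$, for every non-zero rational differential form $\omega$,
\item every $\R$-divisor $P$ which is non-positive on $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
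Part (a) follows from \eqref{eq:excess} and \eqref{eq:compare}. For (b), note that
\[ e_Y(-G,v)=v(G)-v(G_Y)\leq v(G), \]
and apply Lemma \ref{lem:fixed}(b) and \eqref{eq:compare}. Part (c) follows from Proposition \ref{prop:forms} and \eqref{eq:compare}.

For (d), observe that $P_{X_i}$ is non-positive on $R_i$ at each step of an $\cR$-sequence. By Lemma \ref{lem:step}, the numbers $v(P_{X_i})$ do not increase with $i$. Hence $e_Y(P,v)\leq0$.
\end{proof}

\begin{prop}\label{prop:ample}
Assume Notation \ref{notation}. If $\cR$ contains no Calabi--Yau class of $(X,B+M)$, then every ample divisor on $X$ is tame.
\end{prop}

\begin{proof}
It suffices to find one big tame $\R$-divisor $D$. Indeed, for any ample divisor $H$ we may then write $D\equiv\eta H+G$ with $\eta>0$ and $G\geq0$, and $\eta H\equiv D-G$ is tame by Lemma \ref{lem:tame}(b).

Assume that no big class is tame. The big cone is a non-empty open convex cone, so it can be separated from the cone of tame classes. In other words, there exists a non-zero $\gamma\in N_1(X)_\R$ which is non-negative on all big classes and non-positive on all tame classes. We will show that $\gamma$ is a Calabi--Yau class which belongs to $\cR$.

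The class $\gamma$ is movable, since effective classes are limits of big ones. By Lemma \ref{lem:tame}(a) we have $K_X\cdot\gamma=L\cdot\gamma=0$, hence also $(B+M)\cdot\gamma=0$. By Lemma \ref{lem:tame}(d), every linear function which is non-positive on $\cR$ is non-positive on $\gamma$. Since $\cR$ is a closed convex cone, this shows that $\gamma\in\cR$.

It remains to prove that $c_1(\cF)\cdot\gamma\leq0$ for every subsheaf $\cF\subseteq T_X$. Saturating $\cF$ adds an effective divisor to $c_1(\cF)$, so we may assume that $\cF$ is saturated. If $\cF=T_X$, then $c_1(\cF)\cdot\gamma=0$. Otherwise $K_X+c_1(\cF)$ is tame by \eqref{eq:conormal} and Lemma \ref{lem:tame}(c), and therefore
\[ c_1(\cF)\cdot\gamma=\big(K_X+c_1(\cF)\big)\cdot\gamma\leq0. \]
This contradicts the assumption on $\cR$.
\end{proof}

\section{A uniform ample perturbation}\label{sec:perturbation}

We first bound the singularities of all $\cR$-models by counting sections, as is done for programs of general type in \cite{HQZ25}.

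\begin{lem}\label{lem:volume}
Assume Notation \ref{notation}, and let $H$ be a tame ample Cartier divisor on $X$. Then there exists $c_1>0$ such that for every $\cR$-model $Y$:
\begin{enumerate}[\normalfont (a)]
\item $v(G_Y)\leq c_1\,m\,A_Y(v)$ for all valuations $v$, all $m\geq1$ and all $G\in|mH|$,
\item $\hvol(y,Y)\geq H^n/c_1^n$ for every closed point $y\in Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For $G\in|mH|$ we have $v(G_Y)=v(G)+m\,e_Y(H,v)$. Thus (a) follows from Lemma \ref{lem:fixed}(c), from \eqref{eq:compare} and from the tameness of $H$.

For (b), fix $Y$, $y$ and a valuation $v$ with centre $y$. Let $m$ be a positive integer such that $mH_Y$ is Cartier, and let $h$ be a local equation of $mH_Y$ at $y$. We regard the elements of $H^0(X,mH)$ as rational functions. If $s\neq0$ is such a function and $G:=\ddiv_Xs+mH$, then $sh$ is a local equation of the effective divisor $G_Y$. Hence $sh\in\OO_{Y,y}$, and $v(sh)\leq c_1mA_Y(v)$ by (a). Consequently, multiplication by $h$ defines an injective linear map
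\[ H^0(X,mH)\longrightarrow\OO_{Y,y}/\mathfrak a_{k}(v),\qquad\text{where }k:=\lfloor c_1mA_Y(v)\rfloor+1. \]
Comparing dimensions and letting $m\to\infty$, we get $H^n\leq c_1^nA_Y(v)^n\vol(v)$.
\end{proof}

The following is the technical form of our main result.

\begin{thm}\label{thm:technical}
Assume Notation \ref{notation}, and assume that $\cR$ contains no Calabi--Yau class of $(X,B+M)$. Then there exists an ample $\R$-divisor $A$ on $X$ such that every $\cR$-sequence is a sequence of $(L+A)$-flips and divisorial contractions. In particular, there are only finitely many $\cR$-sequences.
\end{thm}

\begin{proof}
The proof has three steps.

\medskip

\emph{Step 1.} In this step we choose the constants. None of them depends on an $\cR$-sequence.

Fix an effective very ample divisor $H$ on $X$. It is tame by Proposition \ref{prop:ample}. Let $c_1$ be as in Lemma \ref{lem:volume}, and let $N$ and $a$ be the integers given by Theorem \ref{thm:XZ} for $\nu:=H^n/c_1^n$. Write $B=\sum b_jB_j$ with $B_j$ prime and $b_j>0$, and recall that $M'=\sum\mu_lM'_l$. The set
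\[ \Lambda:=\Big\{\frac1N\Big(k-\sum b_jk_j-\sum\mu_lk'_l\Big)\ \Big|\ k,k_j,k'_l\in\Z_{\geq0},\ k\leq aN\Big\}\cap\R_{>0} \]
is finite. Pick $\delta>0$ such that any two distinct elements of $\Lambda$ differ by at least $\delta$.

Let $Y$ be an $\cR$-model. By Lemma \ref{lem:volume}(b) and Theorem \ref{thm:XZ}(a), the divisors $NK_Y$, $N(B_j)_Y$ and $N(M_l)_Y$ are Cartier. Hence the numbers $A_Y(v)$, $v\big((B_j)_Y\big)$ and $m_{l,Y}(v)$ lie in $\frac1N\Z_{\geq0}$ for every valuation $v$. By \eqref{eq:logdisc} we infer that
\begin{equation}\label{eq:finite}
A_{Y,B+M}(v)\in\Lambda\quad\text{whenever}\quad A_Y(v)\leq a.
\end{equation}

\medskip

\emph{Step 2.} Let $Y\dashrightarrow Y^+$ be a step of an $\cR$-sequence, and let $\theta\colon Y\to Z$, $C$ and $g$ be as in Lemma \ref{lem:step}. In this step we find a valuation $v$ such that
\begin{equation}\label{eq:valuation}
A_{Y^+}(v)\leq a\quad\text{and}\quad g(v)\geq\delta.
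\end{equation}

By \eqref{eq:excess} and by Lemma \ref{lem:step}(b) applied to $K_Y$, the function $A_Y-A_{Y^+}$ is a constant multiple of the non-negative function $g$. Therefore one of the two models $Y$ and $Y^+$, which we call $Y'$, satisfies
\[ A_{Y'}(v)=\max\{A_Y(v),A_{Y^+}(v)\}\quad\text{for all valuations }v. \]
Choose a closed point $y'\in Y'$ which lies over a point of $\theta(\Exc\theta)$. By Lemma \ref{lem:volume}(b) and Theorem \ref{thm:XZ}(b), there exists a valuation $v$ with centre $y'$ and $A_{Y'}(v)\leq a$. Then both $A_Y(v)$ and $A_{Y^+}(v)$ are at most $a$, so both $A_{Y,B+M}(v)$ and $A_{Y^+,B+M}(v)$ belong to $\Lambda$ by \eqref{eq:finite}. Their difference $g(v)$ is positive by Lemma \ref{lem:step}(a), hence it is at least $\delta$. This proves \eqref{eq:valuation}.

\medskip

\emph{Step 3.} We keep the notation of Step 2. Since $H_Y$ is effective, Lemmas \ref{lem:step}(b) and \ref{lem:volume}(a) give
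\[ \frac{H_Y\cdot C}{-L_Y\cdot C}\,g(v)=v(H_{Y^+})-v(H_Y)\leq v(H_{Y^+})\leq c_1A_{Y^+}(v). \]
Together with \eqref{eq:valuation}, this yields
\[ H_Y\cdot C\leq\frac{c_1a}{\delta}\,(-L_Y\cdot C). \]
Set $A:=\frac{\delta}{2c_1a}H$. Then
\[ (L_Y+A_Y)\cdot C\leq\tfrac12L_Y\cdot C<0, \]
where $A_Y$ denotes here the pushforward of the divisor $A$. Thus $\theta$ is the contraction of an extremal ray which is negative for the pushforward of $L+A$. Over $Z$, this pushforward is numerically a positive multiple of $L_Y$, so $Y\dashrightarrow Y^+$ is the corresponding flip or divisorial contraction. The divisor $A$ does not depend on the step, and the first assertion follows. The second follows from Corollary \ref{cor:Has}.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:technical} with $\cR=N_1(X)_\R$. An infinite MMP would have infinitely many finite initial segments, so it cannot exist.
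\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
All the $X_i$ are isomorphic in codimension one. Under these isomorphisms, effective divisors correspond to each other, and so do saturated subsheaves of the tangent sheaves together with their first Chern classes. Hence the g-pairs on the $X_i$ all have the same Calabi--Yau classes.

Fix a norm on $N_1(X_0)_\R$, and let $\Gamma$ be the set of Calabi--Yau classes of norm one. It is compact, as it is defined by closed conditions. Let $\cR_k$ be the closed convex cone spanned by the rays $R_i$ with $i\geq k$. There are infinitely many $\cR_k$-sequences starting from $X_k$, hence $\Gamma\cap\cR_k\neq\emptyset$ by Theorem \ref{thm:technical}. These compact sets decrease with $k$, so they have a common point.
\end{proof}

In the remaining proofs we use that a non-zero movable class is positive on every big divisor, since the big cone is open.

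\begin{proof}[Proof of Corollary \ref{cor:fibration}]
By Theorem \ref{thm:main} it suffices to show that there is no Calabi--Yau class. Assume that $\gamma$ is one, and set $D:=aK_X+b(B+M)$, so that $D\cdot\gamma=0$. If $S$ is a point, then $D$ is big, which is absurd. Thus we may assume that $\dim S>0$.

Write $K_S=\ddiv_S\vartheta$ for a rational form $\vartheta$ of top degree on $S$, and set $\omega:=f^*\vartheta$. Pullbacks of regular forms are regular, hence $\ddiv_W\omega\geq f^*K_S$. Since $p^*D$ is big over $S$ and $K_S$ is big, the divisor $p^*D+kf^*K_S$ is big for $k\gg0$. Pushing forward to $X$, we conclude that $D+k\ddiv_X\omega$ is big. Therefore $\ddiv_X\omega\cdot\gamma>0$.

On the other hand, let $\cF\subseteq T_X$ be the saturated subsheaf which generically consists of the vector fields tangent to the fibres of $f$. Then $\omega$ is a rational section of $\det(T_X/\cF)^*$. By \eqref{eq:conormal} and Definition \ref{dfn:CY} we have
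\[ \ddiv_X\omega\cdot\gamma=\big(K_X+c_1(\cF)\big)\cdot\gamma\leq0, \]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conic}]
A generically finite cover of a variety of general type is of general type. Hence, after passing to resolutions and to the Stein factorisation, we obtain a resolution $p\colon W\to X$ and a morphism $f\colon W\to S$ with connected fibres onto a smooth projective variety of general type of dimension $n-1$. Since $W$ is uniruled and $S$ is not, a general fibre $F$ of $f$ is a smooth rational curve.

The variety $X$ is klt, so the fibres of $p$ are rationally chain connected by \cite[Corollary 1.6]{HM07}. Thus a general point of a $p$-exceptional prime divisor $E$ lies on a rational curve contracted by $p$. This curve lies in $\Exc p$, hence in $E$. Therefore $E$ is uniruled, and it cannot dominate $S$, which has the same dimension. Consequently $p^*K_X\cdot F=K_W\cdot F=-2$, and Corollary \ref{cor:fibration} applies with $a=-1$ and $b=0$.
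\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
Assume that $\gamma$ is a Calabi--Yau class. Then $T_X$ and its dual are $\gamma$-semistable of slope zero. On a $\Q$-factorial projective variety, reflexive tensor products of torsion-free sheaves which are semistable with respect to a movable class are again semistable by \cite[Theorem 4.2]{GKP16}. Hence $\big(T_X^{\otimes a}\otimes(\Omega^1_X)^{\otimes b}\big)^{**}$ is $\gamma$-semistable of slope zero, and so $D\cdot\gamma\leq0$. This is impossible because $D$ is big. We conclude by Theorem \ref{thm:main}.

Finally, assume that $X$ is smooth and that $T_X$ is big, that is, the tautological line bundle on $\PP(T_X)$ is big. Then by Kodaira's lemma some symmetric power of $T_X$ contains an ample line bundle, and hence so does some tensor power of $T_X$.
\end{proof}

\begin{thebibliography}{GKKP11}

\bibitem[BJ20]{BJ20}
H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

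\bibitem[BZ16]{BZ16}
C.~Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{123} (2016), 283--331.

\bibitem[CP19]{CP19}
F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem[GKKP11]{GKKP11}
D.~Greb, S.~Kebekus, S.~J. Kov\'acs, and Th. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{114} (2011), 87--169.

\bibitem[GKP16]{GKP16}
D.~Greb, S.~Kebekus, and Th. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. IMRN (2016), no.~2, 536--570.

\bibitem[Has26]{Has26}
K.~Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

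\bibitem[HLZ25]{HLZ25}
J.~Han, J.~Liu, and Z.~Zhuang, \emph{Effective termination of general type MMPs in dimension at most five}, arXiv:2509.01501.

\bibitem[HM07]{HM07}
C.~D. Hacon and J.~M\textsuperscript{c}Kernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. \textbf{138} (2007), no.~1, 119--136.

\bibitem[HQZ25]{HQZ25}
J.~Han, L.~Qi, and Z.~Zhuang, \emph{Boundedness in general type MMP}, preprint, 2025.

\bibitem[Kaw92]{Kaw92}
Y.~Kawamata, \emph{Termination of log flips for algebraic 3-folds}, Internat. J. Math. \textbf{3} (1992), no.~5, 653--659.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol. 134, Cambridge University Press, Cambridge, 1998.

\bibitem[Lan26]{Lan26}
A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[Li18]{Li18}
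C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018), no.~1--2, 491--513.

\bibitem[LX20]{LX20}
C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. \textbf{22} (2020), no.~8, 2573--2627.

\bibitem[OAI26]{OAI26}
OpenAI, \emph{Termination for projective log canonical fourfolds with rational boundary}, preprint, 2026, available at github.com/openai/math.

\bibitem[Sho96]{Sho96}
V.~V. Shokurov, \emph{3-fold log models}, J. Math. Sci. \textbf{81} (1996), no.~3, 2667--2699.

\bibitem[Tra26]{Tra26}
P.~Q.~B. Tran, \emph{Termination of flips for uniruled generalized log canonical pairs with positive dimensional maximal rationally connected fibration}, arXiv:2612.30994.

\bibitem[XZ21]{XZ21}
C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), no.~1, 149--176.

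\bibitem[XZ24]{XZ24}
C.~Xu and Z.~Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\end{thebibliography}

\end{document}
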